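\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\Capa}{Cap}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{List Decoding from Deletions at the Optimal Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over large alphabets, synchronization strings give codes of rate close to
$1-\delta$ that can be list decoded from a $\delta$ fraction of worst-case
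deletions. Over a fixed alphabet the best possible rate was unknown, even for
binary codes. We determine it: for every $q\ge2$ and $\delta\le1-1/q$, the
list-decoding capacity of $q$-ary deletion codes is $1-H_q(\delta)$. Thus
deletions and substitutions have exactly the same capacity. The converse holds
at every length. A code of length $n$ that is list decodable from $t$ deletions
with lists of size $L$ has at most $Lq^n/\bigl((q-1)^t\binom{n-1}{t}\bigr)$
codewords.

Deletion balls vary in size by exponential factors, which defeats the usual
sphere-packing argument. Our main technical result is a weighting that corrects
for this variation. If a word with $r$ runs has weight $1/\binom{r+t-1}{t}$,
then the distinct results of deleting $t$ letters from any longer word have
total weight at least one. We prove this by arranging the subsequences as the
leaves of a binary decision tree and establishing a monotonicity property of
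that tree. The same tools give the insertion capacity over every alphabet, the
optimal rate of deletion covering codes, and the deletion capacity with shared
randomness. For mixtures of insertions and deletions, we obtain sharp
expansions at low noise and over large alphabets.
\end{abstract}

\section{Introduction}

Against a $\delta$ fraction of worst-case substitutions, $q$-ary list decoding
is possible at every rate below $1-H_q(\delta)$ and at no rate above it. A
random code reaches the same rate against a $\delta$ fraction of deletions.
Whether a better code exists was open for every alphabet. We show that none
does. In coding terms, this determines how much information survives an
adversarial loss of alignment. In combinatorial terms, it determines how many
short words are needed so that every long word contains one of them as a
subsequence.

\subsection{Motivation and previous work in insertion--deletion coding}

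Haeupler and Shahrasbi~\cite{HS17} showed that attaching a synchronization
string to a codeword converts insertions and deletions into errors at known
coordinates. Xu, Fu, Qiao, and Tao~\cite{XFQT26} recently proved that such
strings exist over three letters for a fixed parameter, and three is the least
possible. Their result settles how small the index can be. Behind it lies the
question that the index was introduced to address: which rates are possible on
a given alphabet? Indexing answers this only in the limit of large alphabets,
because it spends part of every symbol on position information.

For unique decoding, the exact rate is unknown even for substitutions. For list
decoding, the substitution case is classical~\cite{ZP81,Eli91}, so this is the
setting in which one can hope for an exact answer. Throughout, $\Sigma$ is an
alphabet of size $q\ge2$, and
\[
 H_q(p)=p\log_q(q-1)-p\log_qp-(1-p)\log_q(1-p).
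\]
We write $h=H_2$.

\begin{definition}[List-decoding capacity]
A code $\cC\subseteq\Sigma^n$ is \emph{$(g,t,L)$-list decodable} if every word
can be produced from at most $L$ codewords by at most $g$ insertions and at
most $t$ deletions. For $\gamma\ge0$ and $0\le\delta<1$, the \emph{capacity}
$\Capa_q(\gamma,\delta)$ is the supremum of the rates $R$ such that, for all
large $n$, there is a
$(\lfloor\gamma n\rfloor,\lfloor\delta n\rfloor,n^{O(1)})$-list decodable code
with at least $q^{Rn}$ codewords.
\end{definition}

Guruswami and Wang~\cite{GW17} constructed positive-rate binary codes that are
list decodable from any deletion fraction below $1/2$. Haeupler, Shahrasbi, and
Sudan~\cite{HSS18} used synchronization strings to approach rate $1-\delta$
over large alphabets, for every fixed $\gamma$. Guruswami, Haeupler, and
Shahrasbi~\cite{GHS20} determined the region in which the capacity is positive.
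Inside that region only upper and lower bounds were
available~\cite{HSS18,LTX21,HS22}. For binary deletions they read
\begin{equation}\label{eq:old}
 1-h(\delta)\le\Capa_2(0,\delta)\le1-2\delta,
\end{equation}
and the two sides differ even in their order of vanishing at $\delta=1/2$. Most
recently, Con, Doron, and Ribeiro~\cite{CDR26} determined the binary insertion
capacity and improved the upper bound in \eqref{eq:old}. The deletion capacity
remained open.

\subsection{Sphere packing and the irregularity of deletion balls}

Write $y\preceq x$ if $y$ is a subsequence of $x$, and let $D_t(x)$ be the set
of distinct subsequences of $x$ of length $|x|-t$. A \emph{run} is a maximal
block of equal letters, and $r(y)$ is the number of runs of $y$.

One direction of the problem is perfectly regular. Every word of length $n-t$
has exactly
\[
 V_q(n,t)=\sum_{i=0}^t\binom ni(q-1)^i
\]
supersequences of length $n$. This is also the volume of a Hamming ball, which
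explains why random codes behave alike in the two error models.

A converse needs the other direction. There the ball $D_t(x)$ has one element
when $x$ is constant, and exponentially many when $x$ alternates and $t$ is
linear in $n$. For fixed $t$, one can discard the few words with small balls
and pack the rest~\cite{Lev66}. For linear $t$, the words with small balls are
numerous enough to hold a code of the rate in question. A code might therefore
hope to beat the random one by favoring such words. This kind of gain does
occur for independent random deletions, where codewords with long runs are
useful~\cite{DG06,MD06}.

\subsection{Our results}

\begin{theorem}[Deletion capacity]\label{thm:capacity}
For every $q\ge2$ and $0\le\delta\le1-1/q$,
\[
 \Capa_q(0,\delta)=1-H_q(\delta).
\]
For larger $\delta$ the capacity is zero. In the stated range, lists of size
$\lceil1/\eps\rceil$ suffice at rate $1-H_q(\delta)-\eps-o(1)$, whereas rate
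$1-H_q(\delta)+\eps$ forces lists of size $q^{\eps n-o(n)}$.
\end{theorem}

The achievability statement is the standard random-coding bound. The new part
is the converse, which we prove in a non-asymptotic form.

\begin{theorem}[Hamming bound for deletions]\label{thm:hamming}
Let $0\le t<n$. Every $(0,t,L)$-list decodable code $\cC\subseteq\Sigma^n$
satisfies $|\cC|\le L\,T_q(n,t)$, where
\begin{equation}\label{eq:T}
 T_q(n,t)=\frac{q\sum_{s=t}^{n-1}\binom{n-1}{s}(q-1)^s}{(q-1)^t\binom{n-1}{t}}
 \le\frac{q^n}{(q-1)^t\binom{n-1}{t}}.
\end{equation}
If $t<(1-1/q)n$, then moreover
\begin{equation}\label{eq:T-vs-V}
 T_q(n,t)\le\Bigl(1-\frac{qt}{(q-1)n}\Bigr)^{-1}\frac{q^n}{V_q(n,t)}.
\end{equation}
\end{theorem}

So deletion codes obey the Hamming bound up to a constant factor for every
fixed $\delta<1-1/q$, and up to a factor $1+o(1)$ when $t=o(n)$.

\subsubsection*{From one deletion to all deletion counts}

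For $t=1$ the quantity $T_q(n,t)$ equals $(q^n-q)/((q-1)(n-1))$, the bound of
Kulkarni and Kiyavash~\cite{KK13}. Their method is to weight the possible
received words so that every deletion ball has weight at least one. For general
$t$ they give $y$ the weight $1/|D_t(y)|$. We use their method with the
following weights, which are never larger, since
$|D_t(y)|\le\binom{r(y)+t-1}{t}$~\cite{Lev66}.

\begin{theorem}[Weighted subsequence inequality]\label{thm:weights}
For every word $x$, over any alphabet, and every $0\le t<|x|$,
\begin{equation}\label{eq:weights}
 \sum_{y\in D_t(x)}\binom{r(y)+t-1}{t}^{-1}\ge1.
\end{equation}
\end{theorem}

Equality holds whenever all runs of $x$ are longer than $t$. In that case
$D_t(x)$ has exactly $\binom{r(x)+t-1}{t}$ elements, each with $r(x)$ runs. For
other words the ball may be exponentially smaller than this binomial
coefficient. The theorem says that the shortage is always repaid by
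subsequences with fewer runs, which carry larger weights.

\subsubsection*{Insertions and further consequences}

The decision tree used to prove Theorem~\ref{thm:weights} also yields optimal
codes for insertions. The binary case of the next theorem is due to Con, Doron,
and Ribeiro~\cite{CDR26}.

\begin{theorem}[Insertion capacity]\label{thm:insertions}
For every $q\ge2$ and $0\le\gamma\le q-1$,
\[
 \Capa_q(\gamma,0)=(1+\gamma)\Bigl(1-H_q\Bigl(\frac{\gamma}{1+\gamma}\Bigr)\Bigr).
\]
For larger $\gamma$ the capacity is zero.
\end{theorem}

When both kinds of error occur we do not obtain an exact formula, but we
determine the capacity in two limits.

\begin{theorem}[Mixed errors]\label{thm:mixed}
Put $\mu=1-\delta+\gamma$.
\begin{enumerate}
\item[\textup{(i)}] For fixed $q$, as $\gamma+\delta\to0$,
\[
 \Capa_q(\gamma,\delta)=1+\gamma-H_q(\gamma)-H_q(\delta)+o(\gamma+\delta).
\]
\item[\textup{(ii)}] For fixed $\gamma\ge0$ and $0\le\delta<1$, as $q\to\infty$,
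\[
 \Capa_q(\gamma,\delta)=1-\delta-\frac{h(\delta)+\mu\,h(\gamma/\mu)+o(1)}{\log_2q}.
\]
\end{enumerate}
\end{theorem}

It was known that list decoding at rate $1-\delta-\eps$ needs an alphabet of
size exponential in $1/\eps$~\cite{HSS18}. Part~(ii) identifies the constant in
the exponent. In Section~\ref{sec:covering} we also show that $1-H_q(\delta)$
is the optimal rate of deletion covering codes, and the capacity for unique
decoding when sender and receiver share secret randomness.

\subsection{Proof overview}

We outline the converse in Theorem~\ref{thm:capacity}.

\paragraph{A decision tree for subsequences.}
Scan $x$ from left to right and remember the last letter kept. A letter equal
to the remembered one must be kept. At any other letter there is a choice:
delete it, or keep it and thereby start a new run. Every distinct subsequence
arises from exactly one sequence of choices. If each choice is a deletion with
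probability $\theta$, the probabilities of the outcomes sum to one:
\begin{equation}\label{eq:identity}
 \sum_{y\preceq x}\theta^{|x|-|y|}(1-\theta)^{r(y)}=1
 \qquad\text{for every }x.
\end{equation}
The right-hand side does not depend on $x$. In this weighted sense, all words
have equally many subsequences.

\paragraph{Fixing the number of deletions.}
Identity \eqref{eq:identity} mixes all output lengths, and the value of
$\theta$ that typically causes $t$ deletions depends on $x$. The weights in
Theorem~\ref{thm:weights} combine all values of $\theta$, because for $t\ge1$
\[
 \binom{r+t-1}{t}^{-1}=t\int_0^1\theta^{t-1}(1-\theta)^{r-1}\,d\theta.
\]
To analyze them, order $t$ deletions and $r$ keeps uniformly at random. Let
$a(t,r)$ be the probability that the scan still has a choice to make after
these have been carried out. We show that $a(t,r)$ is nonincreasing in $t$. It
follows that the subsequences in $D_t(x)$ with $r$ runs have weight at least
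$a(t,r-1)-a(t,r)$. These differences telescope to $a(t,0)=1$.

\paragraph{Proving monotonicity.}
The monotonicity is false for individual sequences of choices. On $x=010000$,
the sequence \emph{delete, keep, delete, delete} leaves the scan unfinished.
Once its first deletion is removed, the scan ends after \emph{keep, delete}. We
therefore work with the generating polynomial of the tree. Monotonicity becomes
the statement that a first-order differential operator maps this polynomial to
one with nonnegative coefficients, and that statement has an inductive proof.

\paragraph{Summing the weights.}
The weight of $y$ depends only on $r(y)$. A binomial identity evaluates the
total weight of $\Sigma^{n-t}$ as $T_q(n,t)$, and double counting bounds the
code.

\subsection{Related work}

\paragraph{List decoding.}
The survey~\cite{HS21} describes the constructions based on synchronization
strings and the earlier capacity bounds. Our lower bounds follow the usual
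random-coding argument, as in~\cite{HSS18,LTX21,HS22}. The upper bound in
Theorem~\ref{thm:insertions} is the elementary packing bound; what is added for
$q>2$ is the matching code. That code is sampled from a Markov source, an idea
used for random deletions by Diggavi and Grossglauser~\cite{DG06}.

\paragraph{Packing and covering.}
Fractional covers were applied to deletion codes in~\cite{KK13} and studied for
general channels in~\cite{FVY15}. Inequality \eqref{eq:weights} resembles the
LYM inequality~\cite{Lub66}, with the direction reversed. For $L=1$,
Theorem~\ref{thm:hamming} bounds the rate of a code correcting $\delta n$
deletions by $1-H_q(\delta)$, which improves the Elias-type bound
$(1-H_q(\delta))/(1-\delta)$ of Yasunaga~\cite{Yas24}. We do not claim
optimality for $L=1$, where one can also exploit the equivalence of insertions
and deletions~\cite{CK14}. Covering codes of fixed deletion radius were studied
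by Lenz, Rashtchian, Siegel, and Yaakobi~\cite{LRSY21}.

\paragraph{Random errors.}
For substitutions, the list-decoding capacity equals the Shannon capacity of
the symmetric channel. Theorem~\ref{thm:capacity} should not be confused with
its Shannon counterpart. The capacity under independent deletions is unknown,
and it is positive for every deletion probability below one~\cite{MD06}.
Low-noise expansions for that channel appear in~\cite{KM13}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects standard tools, and Section~\ref{sec:scan}
builds the decision tree. Section~\ref{sec:main} proves
Theorems~\ref{thm:capacity}--\ref{thm:weights}. Section~\ref{sec:insertions}
treats insertions and mixed errors, and Section~\ref{sec:covering} treats
covering codes and shared randomness. The appendix contains the two upper
bounds in Theorem~\ref{thm:mixed}.

\section{Preliminaries}\label{sec:prelim}

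We use the standard estimates
\begin{equation}\label{eq:entropy}
 \frac{q^{nH_q(t/n)}}{n+1}\le\binom nt(q-1)^t\le V_q(n,t)\le q^{nH_q(t/n)}
 \qquad\bigl(0\le t\le(1-1/q)n\bigr).
\end{equation}
The length of a longest common subsequence of $x$ and $y$ is $\LCS(x,y)$. In
asymptotic statements, $t=\lfloor\delta n\rfloor$ and
$g=\lfloor\gamma n\rfloor$.

\subsection{Subsequences and decoding balls}

Fix $n$, $t<n$, and $g$. Put $m=n-t+g$, and for $y\in\Sigma^m$ let
\[
 B(y)=\{x\in\Sigma^n:\LCS(x,y)\ge n-t\}.
\]
Every $x\in\Sigma^n$ lies in some $B(y)$. When $g=0$, the conditions
$x\in B(y)$ and $y\in D_t(x)$ are the same.

\begin{lemma}[One received length suffices]\label{lem:normal}
A code $\cC\subseteq\Sigma^n$ is $(g,t,L)$-list decodable if and only if
$|\cC\cap B(y)|\le L$ for all $y\in\Sigma^m$.
\end{lemma}

\begin{proof}
A word $y'$ can be produced from $x$ exactly when
$\LCS(x,y')\ge\max\{n-t,|y'|-g\}$. For $|y'|=m$ this says $x\in B(y')$.
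Otherwise, pad or truncate $y'$ to a word $y$ of length $m$. Padding does not
decrease the LCS, and truncation decreases it by at most $|y'|-m$. In both
cases every $x$ that can produce $y'$ lies in $B(y)$.
\end{proof}

\begin{lemma}[Supersequence count; see~\cite{Lev01}]\label{lem:super}
Every $y\in\Sigma^{n-t}$ has exactly $V_q(n,t)$ supersequences in $\Sigma^n$.
\end{lemma}

\begin{proof}
Identify $\Sigma$ with $\mathbb Z_q$, extend $y$ by zeros, and place a pointer
on its first letter. Read $x\in\Sigma^n$ from left to right. Let $e_i$ be $x_i$
minus the letter under the pointer, and advance the pointer when $e_i=0$. The
map $x\mapsto e$ is a bijection of $\Sigma^n$. Since greedy matching is
optimal, $y\preceq x$ exactly when $e$ has at least $n-t$ zero entries.
\end{proof}

\subsection{Covering and random-coding tools}

A function $w\colon\Sigma^m\to[0,\infty)$ is a \emph{fractional cover} of
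$X\subseteq\Sigma^n$ if $\sum_{y:\,x\in B(y)}w(y)\ge1$ for every $x\in X$. Its
\emph{total weight} is $\sum_yw(y)$.

\begin{lemma}[Covers bound codes]\label{lem:cover}
If $X$ has a fractional cover of total weight $T$, then every $(g,t,L)$-list
decodable code satisfies $|\cC\cap X|\le LT$.
\end{lemma}

\begin{proof}
We have $|\cC\cap X|\le\sum_{x\in\cC}\sum_{y:\,x\in B(y)}w(y)
=\sum_yw(y)\,|\cC\cap B(y)|\le LT$.
\end{proof}

\begin{lemma}[Sources give codes]\label{lem:random}
Let $P$ be a distribution on $\Sigma^n$ with $P(B(y))\le q^{-Rn}$ for all
$y\in\Sigma^m$. Let $0<\eps\le R$ and $L=\lceil m/(\eps n)\rceil$. Then there is
a $(g,t,L)$-list decodable code with at least
$\lfloor q^{(R-\eps)n}\rfloor/L$ codewords.
\end{lemma}

\begin{proof}
Draw $\lfloor q^{(R-\eps)n}\rfloor$ independent samples from $P$. The
probability that some $B(y)$ receives $L+1$ of them is at most
$q^mq^{-\eps n(L+1)}<1$. Fix an outcome in which this does not happen. No word
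is then drawn more than $L$ times, and the distinct samples form the code.
\end{proof}

\section{The scanning process: subsequences as a decision tree}\label{sec:scan}

Let $*$ be a symbol outside $\Sigma$.

\begin{definition}[Scan]
A \emph{scan} of $x$ from a state $c\in\Sigma\cup\{*\}$ reads $x$ from left to
right. If the next letter equals the current state, it is kept. Otherwise the
scan makes a \emph{choice}. It either deletes the letter and leaves the state
unchanged, or keeps the letter and makes it the new state. The \emph{output} is
the word of kept letters.
\end{definition}

The sequences of choices form a finite binary tree. Its leaves are the complete
scans, and its internal nodes are the sequences after which another choice
remains to be made. Give a node the monomial $u^dv^r$ if it is reached by
choosing to delete $d$ times and choosing to keep $r$ times. Forced keeps are
not counted. Let $F_c(x)$ be the sum of these monomials over the leaves, and
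let $G_c(x)$ be their sum over the internal nodes. Both are polynomials in
$u,v$ with nonnegative coefficients.

\begin{lemma}[Each subsequence occurs once]\label{lem:bijection}
For every word $x$,
\[
 F_*(x)=\sum_{y\preceq x}u^{|x|-|y|}v^{r(y)},
\]
where the sum is over distinct subsequences, including the empty one.
\end{lemma}

\begin{proof}
Consider positions $i_1<\dots<i_k$, and put $i_{k+1}=|x|+1$. The only
restriction on a scan is that it cannot delete a letter equal to its state.
Hence some scan from $*$ keeps exactly these positions if and only if, for each
$j\le k$, the letter $x_{i_j}$ does not occur strictly between $i_j$ and
$i_{j+1}$.

For a prescribed output $y=y_1\cdots y_k$, this condition says that $i_j$ is the
last occurrence of $y_j$ before $i_{j+1}$. It determines $i_k,\dots,i_1$ in
turn, so at most one scan outputs $y$. If $y$ is embedded in $x$ at positions
$p_1<\dots<p_k$, then downward induction shows that $i_j$ exists and is at
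least $p_j$. Thus exactly one scan outputs $y$. In it every deletion is a
choice, and a keep is a choice exactly when it begins a run of $y$.
\end{proof}

For the empty word, $F_c=1$ and $G_c=0$. Inspecting the first letter gives the
recurrences
\begin{align}
 F_s(sx)&=F_s(x), & G_s(sx)&=G_s(x),\label{eq:rec-equal}\\
 F_c(sx)&=uF_c(x)+vF_s(x), & G_c(sx)&=1+uG_c(x)+vG_s(x)
 \qquad(c\ne s).\label{eq:rec}
\end{align}

\begin{lemma}[Leaves and internal nodes]\label{lem:leaves}
For every word $x$ and state $c$,
\[
 F_c(x)=1-(1-u-v)\,G_c(x).
\]
\end{lemma}

\begin{proof}
Every node other than the root is a child of exactly one internal node. Summing
the monomials of all nodes in two ways gives $F_c+G_c=1+(u+v)G_c$.
\end{proof}

Setting $u=\theta$ and $v=1-\theta$ in these two lemmas proves
\eqref{eq:identity}. As an example, for $x=010$ we have
\[
 G_*=1+u+v+u^2+uv+v^2,\qquad F_*=u^3+2u^2v+uv+2uv^2+v^3.
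\]
The terms of $F_*$ correspond to the empty word, the words $0$ and $1$, the
word $00$, the words $01$ and $10$, and the word $010$.

\section{The deletion capacity}\label{sec:main}

Call a polynomial \emph{nonnegative} if all its coefficients are nonnegative.
We first show that prepending a letter to $x$ cannot decrease any coefficient
of $G_c(x)$. This gives the monotonicity described in the overview, from which
the three theorems follow.

\subsection{Monotonicity of the decision tree}

For a state $c$ and a letter $s\ne c$, define
\begin{equation}\label{eq:Delta}
 \Delta_{c,s}(x)=G_c(sx)-G_c(x)=1-(1-u)G_c(x)+vG_s(x).
\end{equation}
The second expression comes from \eqref{eq:rec}.

\begin{lemma}[Prepending a letter]\label{lem:Delta}
The polynomial $\Delta_{c,s}(x)$ is nonnegative for every word $x$ and all
$c\ne s$.
\end{lemma}

\begin{proof}
We use induction on $|x|$, simultaneously for all pairs $c\ne s$. For the empty
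word the polynomial is $1$. We now compute $\Delta_{c,s}(ax)$ for a letter $a$.
Polynomials written without an argument are evaluated at $x$.

If $a=s$, then \eqref{eq:rec-equal} and \eqref{eq:rec} give
\[
 \Delta_{c,s}(ax)=1-(1-u)(1+uG_c+vG_s)+vG_s=u\,\Delta_{c,s}.
\]
If $a=c$, then $c$ is a letter, $G_c(ax)=G_c$, and
$G_s(ax)=G_s+\Delta_{s,c}$. Hence
\[
 \Delta_{c,s}(ax)=\Delta_{c,s}+v\,\Delta_{s,c}.
\]
If $a\notin\{c,s\}$, then
\begin{align*}
 \Delta_{c,s}(ax)
 &=1-(1-u)(1+uG_c+vG_a)+v(1+uG_s+vG_a)\\
 &=u\bigl(1-(1-u)G_c+vG_s\bigr)+v\bigl(1-(1-u-v)G_a\bigr)\\
 &=u\,\Delta_{c,s}+vF_a,
\end{align*}
where the last step is Lemma~\ref{lem:leaves}. All three expressions are
nonnegative by the induction hypothesis and the nonnegativity of $F_a$.
\end{proof}

\begin{lemma}[Monotonicity in the number of deletions]\label{lem:monotone}
Let $A(t,r)$ be the coefficient of $u^tv^r$ in $G_*(x)$. For all $t\ge1$ and
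$r\ge0$,
\begin{equation}\label{eq:monotone}
 t\,A(t,r)\le(r+t)\,A(t-1,r).
\end{equation}
\end{lemma}

\begin{proof}
Define a linear operator on polynomials by
\[
 \cL G=G+v\,\partial_vG-(1-u)\,\partial_uG.
\]
The coefficient of $u^{t-1}v^r$ in $\cL G_*(x)$ is $(r+t)A(t-1,r)-tA(t,r)$. It
therefore suffices to prove that $\cL G_c(x)$ is nonnegative for every word $x$
and state $c$.

The product rule gives
\[
 \cL1=1,\qquad \cL(uG)=u\,\cL G-(1-u)G,\qquad \cL(vG)=v\,\cL G+vG.
\]
Applying $\cL$ to \eqref{eq:rec} and using \eqref{eq:Delta}, we obtain for
$c\ne s$
\[
 \cL G_c(sx)=u\,\cL G_c(x)+v\,\cL G_s(x)+\Delta_{c,s}(x).
\]
For $c=s$ we have $\cL G_s(sx)=\cL G_s(x)$, and for the empty word $\cL G_c=0$.
The claim follows by induction on $|x|$ from Lemma~\ref{lem:Delta}.
\end{proof}

\subsection{Weighting the deletion ball}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
For $t=0$ the sum has one term, equal to $1$. Let $1\le t<|x|$, and let
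$E(t,r)$ be the number of words in $D_t(x)$ with $r$ runs. By
Lemma~\ref{lem:bijection}, this is the coefficient of $u^tv^r$ in $F_*(x)$. For
$r\ge1$, Lemma~\ref{lem:leaves} and \eqref{eq:monotone} give
\[
 E(t,r)=A(t,r-1)+A(t-1,r)-A(t,r)\ge A(t,r-1)-\frac r{r+t}\,A(t,r).
\]
Put $a(t,r)=A(t,r)/\binom{r+t}{t}$. Since
$\binom{r+t}{t}=\frac{r+t}{r}\binom{r+t-1}{t}$, division by
$\binom{r+t-1}{t}$ yields
\[
 E(t,r)\binom{r+t-1}{t}^{-1}\ge a(t,r-1)-a(t,r).
\]
Sum over $r\ge1$. The tree is finite, so $a(t,r)=0$ for large $r$, and the
right-hand side sums to $a(t,0)=A(t,0)$. A scan that deletes the first $t$
letters is still in state $*$ and has a letter left to read. It therefore faces
another choice, and $A(t,0)=1$.
\end{proof}

\subsection{All lengths and all error fractions}

\begin{proof}[Proof of Theorem~\ref{thm:hamming}]
By Theorem~\ref{thm:weights}, the function
\begin{equation}\label{eq:w}
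 w(y)=\binom{r(y)+t-1}{t}^{-1},\qquad y\in\Sigma^{n-t},
\end{equation}
is a fractional cover of $\Sigma^n$. Exactly $q(q-1)^{r-1}\binom{n-t-1}{r-1}$
words of length $n-t$ have $r$ runs. Also,
\[
 \binom{n-1}{t}\binom{n-t-1}{r-1}=\binom{n-1}{r+t-1}\binom{r+t-1}{t}.
\]
The total weight is therefore
\[
 \sum_{r=1}^{n-t}q(q-1)^{r-1}\binom{n-1}{r+t-1}\Big/\binom{n-1}{t}=T_q(n,t),
\]
where we substituted $s=r+t-1$. Lemma~\ref{lem:cover} bounds the code, and the
binomial theorem gives the inequality in \eqref{eq:T}.

Now suppose $t<(1-1/q)n$. In the sum defining $V_q(n,t)$, the ratio of each term
to the next is at most $\rho=t/((q-1)(n-t))<1$. Hence
\[
 V_q(n,t)\le\frac{\binom nt(q-1)^t}{1-\rho}
 =\frac{n}{n-qt/(q-1)}\binom{n-1}{t}(q-1)^t,
\]
which gives \eqref{eq:T-vs-V}.
\end{proof}

No choice of weights can do much better. Summing the covering condition over
$x\in\Sigma^n$ and using Lemma~\ref{lem:super} shows that every fractional
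cover has total weight at least $q^n/V_q(n,t)$.

\begin{proof}[Proof of Theorem~\ref{thm:capacity}]
Let $\delta\le1-1/q$. Since $\binom{n-1}{t}\ge\binom nt/n$, the bounds
\eqref{eq:T} and \eqref{eq:entropy} give
\begin{equation}\label{eq:T-asymptotic}
 T_q(n,t)\le n(n+1)\,q^{n(1-H_q(t/n))}=q^{n(1-H_q(\delta))+o(n)}.
\end{equation}
By Theorem~\ref{thm:hamming}, a code of rate $1-H_q(\delta)+\eps$ needs
$L\ge q^{\eps n-o(n)}$.

For achievability, let $P$ be uniform on $\Sigma^n$. Lemma~\ref{lem:super} gives
$P(B(y))=V_q(n,t)/q^n\le q^{-n(1-H_q(\delta))}$, and Lemma~\ref{lem:random}
applies with $m\le n$. Finally, the capacity is nonincreasing in $\delta$ and
vanishes at $\delta=1-1/q$.
\end{proof}

\section{From deletions to insertions and mixed errors}\label{sec:insertions}

So far the decision tree has given a lower bound on the weight of the
subsequences of a codeword. Identity \eqref{eq:identity} also gives an upper
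bound on the weight of the subsequences of a received word. That is the
estimate needed for random coding against insertions.

\begin{proposition}[Codes from a Markov source]\label{prop:markov}
Let $\mu=1-\delta+\gamma$ and $p=\gamma/\mu$. If $\delta\le1-1/q$ and
$p<1-1/q$, then
\[
 \Capa_q(\gamma,\delta)\ge1+\gamma-\mu H_q(p)-H_q(\delta)+\delta\log_q(1-p).
\]
\end{proposition}

\begin{proof}
The case $\gamma=0$ is contained in Theorem~\ref{thm:capacity}. Otherwise put
$\theta=qp/(q-1)\in(0,1)$ and $Z=1+(q-1)(1-\theta)=q(1-p)$. Then
\[
 P(x)=\frac{(1-\theta)^{r(x)-1}}{qZ^{n-1}}
\]
is a distribution on $\Sigma^n$. Under it the first letter is uniform, and each
later letter repeats its predecessor with probability $1/Z$ and is otherwise
uniform among the remaining letters.

Every $x\in B(y)$ is a supersequence of some $z\in D_g(y)$, and then
$r(x)\ge r(z)$. Lemma~\ref{lem:super}, followed by \eqref{eq:identity} for the
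word $y$, gives
\[
 P(B(y))\le\frac{V_q(n,t)}{qZ^{n-1}}\sum_{z\in D_g(y)}(1-\theta)^{r(z)-1}
 \le\frac{V_q(n,t)}{qZ^{n-1}(1-\theta)\,\theta^{g}}.
\]
By Lemma~\ref{lem:random}, the capacity is at least
$\log_qZ+\gamma\log_q\theta-H_q(\delta)$. Since $\mu p=\gamma$ and
$\mu(1-p)=1-\delta$, we have
\[
 \log_qZ+\gamma\log_q\theta=1+\gamma-\mu H_q(p)+\delta\log_q(1-p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:insertions}]
For $\gamma<q-1$, the lower bound is Proposition~\ref{prop:markov} with
$\delta=0$. By Lemma~\ref{lem:super}, the constant function $1/V_q(n+g,g)$ on
$\Sigma^{n+g}$ is a fractional cover. Lemma~\ref{lem:cover} and
\eqref{eq:entropy} give the upper bound for all $\gamma\le q-1$. This bound is
zero at $\gamma=q-1$, and the capacity is nonincreasing in $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
For (i), note that
\[
 \mu H_q(p)-H_q(\gamma)
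 =\gamma\log_q\mu-(1-\delta)\log_q(1-p)+(1-\gamma)\log_q(1-\gamma).
\]
This is $O(\gamma(\gamma+\delta))$, and $\delta\log_q(1-p)=O(\gamma\delta)$.
Proposition~\ref{prop:markov} therefore gives the lower bound.

For (ii), take $P$ uniform. We have $|B(y)|\le\binom mgV_q(n,t)$. When $q$ is
large enough that $\delta\le1-1/q$, Lemma~\ref{lem:random} gives
\[
 \Capa_q(\gamma,\delta)\ge1-H_q(\delta)-\frac{\mu\,h(\gamma/\mu)}{\log_2q}
 \ge1-\delta-\frac{h(\delta)+\mu\,h(\gamma/\mu)}{\log_2q}.
\]
The matching upper bounds are Propositions~\ref{prop:low-noise}
and~\ref{prop:large-q}.
\end{proof}

\begin{corollary}[Optimal alphabet size]
Fix $(\gamma,\delta)\ne(0,0)$. As $\eps\to0$, the least $q$ with
$\Capa_q(\gamma,\delta)\ge1-\delta-\eps$ is
$2^{(h(\delta)+\mu h(\gamma/\mu)+o(1))/\eps}$.
\end{corollary}

\begin{proof}
We have $H_q(s)>s$ for $0<s\le1-1/q$. Theorems~\ref{thm:capacity}
and~\ref{thm:insertions} thus show that $\Capa_q(\gamma,\delta)<1-\delta$ for
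each fixed $q$. The least admissible $q$ therefore tends to infinity, and
Theorem~\ref{thm:mixed}(ii) applies.
\end{proof}

\section{Covering codes and randomized coding}\label{sec:covering}

The weights \eqref{eq:w} do not depend on any code. They can be rounded to a
single small set of received words, or used to define a single channel that
defeats every code above capacity.

\subsection{Deletion covering codes}

Let $K_q(n,t)$ be the least size of a set $Y\subseteq\Sigma^{n-t}$ such that
every word in $\Sigma^n$ has a subsequence in $Y$.

\begin{theorem}[Optimal covering rate]
For $0\le t<n$,
\[
 \frac{q^n}{V_q(n,t)}\le K_q(n,t)\le\bigl\lceil T_q(n,t)\,n\ln q\bigr\rceil.
\]
In particular, $K_q(n,\lfloor\delta n\rfloor)=q^{n(1-H_q(\delta))+o(n)}$ for
$\delta\le1-1/q$.
\end{theorem}

\begin{proof}
The lower bound follows from Lemma~\ref{lem:super}. Write $T=T_q(n,t)$, and draw
$\lceil Tn\ln q\rceil$ independent words from the distribution $w/T$. Each draw
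lands in $D_t(x)$ with probability at least $1/T$. A given $x$ is therefore
missed by all draws with probability less than $q^{-n}$, so some outcome misses
no $x$. The last assertion follows from \eqref{eq:entropy} and
\eqref{eq:T-asymptotic}.
\end{proof}

\subsection{Shared randomness}

Suppose that the encoder and decoder share a secret random key, as in the
private codes of Langberg~\cite{Lan04}. The adversary sees the transmitted
word, but not the key, and deletes at most $\lfloor\delta n\rfloor$ letters.
The message is uniform, and the decoder must recover it with probability
tending to one.

\begin{theorem}[Capacity with a secret key]
For $\delta\le1-1/q$, the capacity in this model is $1-H_q(\delta)$. More
precisely, for each $t<n$ there is one channel making exactly $t$ deletions on
which every scheme with $M$ messages and lists of size $L$ succeeds with
probability at most $L\,T_q(n,t)/M$.
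\end{theorem}

\begin{proof}
On input $x$, let the channel output $y\in D_t(x)$ with probability
proportional to $w(y)$. The normalizing sum is at least one by
Theorem~\ref{thm:weights}, so this probability is at most $w(y)$. Fix the key
and all other randomness of the scheme. Each $y$ is decoded to at most $L$
messages, so the success probability is at most $(L/M)\sum_yw(y)$. Averaging
gives the stated bound, and \eqref{eq:T-asymptotic} gives the converse.

For achievability, let the key be a table of $M$ independent uniform codewords.
The decoder outputs a message whose codeword contains the received word. The
other $M-1$ codewords are independent of the received word. The error
probability is thus at most $MV_q(n,t)/q^n$, which tends to zero at every rate
below $1-H_q(\delta)$.
\end{proof}

\section{Consequences and open directions}

The list-decoding capacity is now known on every alphabet when the errors are
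all deletions or all insertions. Both answers come from one decision tree. A
bias toward long runs appears on the shorter word in each case: in the
adversary's weights for deletions, and in the codebook for insertions.

The deletion result can also be read as a limit on entropy arguments such as
the one in~\cite{XFQT26}, where a source must make every ball unlikely. For an
arbitrary random word $X\in\Sigma^n$, averaging \eqref{eq:weights} shows that
some $y\in\Sigma^{n-t}$ satisfies $\Pr[y\preceq X]\ge1/T_q(n,t)$. For a fixed
deletion fraction below $1-1/q$, no source avoids all fixed subsequences better
than the uniform one, apart from a constant factor.

Two questions remain. The first is the exact value of $\Capa_q(\gamma,\delta)$
when both parameters are positive and $q$ is fixed. A codeword and a received
word may then have many longest common subsequences, and our tree does not
select one of them. The second is explicitness. The codes here are random and
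come with no efficient decoder, so reaching rate $1-H_q(\delta)$ efficiently on
a fixed alphabet is still open.

\appendix

\section{Upper bounds for mixed errors}

Both bounds use fractional covers built from blocks. Neither depends on
Theorem~\ref{thm:weights}.

\subsection{Low noise}

\begin{proposition}\label{prop:low-noise}
For fixed $q$, as $\gamma+\delta\to0$,
\[
 \Capa_q(\gamma,\delta)\le1+\gamma-H_q(\gamma)-H_q(\delta)+o(\gamma+\delta).
\]
\end{proposition}

\begin{proof}
Fix $0<\eta<1/4$. A block of length $b=a+\ell$ consists of an \emph{active part}
of length $a$ followed by a \emph{guard} of length $\ell$. Call the block
\emph{good} if its active part has at least $(1-\eta)(1-1/q)a$ runs and its
guard does not have period $2$. Choose $\ell$ and then $a$ so large that
$a/b\ge1-\eta$ and a uniform block is good with probability at least
$1-\eta/2$.

Cut $x\in\Sigma^n$ into $N=\lfloor n/b\rfloor$ blocks and a remainder. Call $x$
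\emph{regular} if at least $(1-\eta)N$ of its blocks are good. By Hoeffding's
inequality, at most $q^ne^{-\eta^2N/2}$ words are not regular.

Let $x$ be regular. Select $t$ good blocks and delete one letter from the active
part of each. Select $g$ other good blocks and insert one letter into the active
part of each. An active part has at least $(1-\eta)(1-1/q)a$ distinct deletion
results, one for each run. By Lemma~\ref{lem:super}, it has at least $(q-1)a$
distinct insertion results.

Different selections of blocks and results give different words. To see this,
consider the first block in which two selections differ. This block is good, and
it starts at the same position in both outputs. If the two resulting active
parts have equal length, then they differ as words. Otherwise their lengths
differ by $1$ or $2$. Equal outputs would then contain the guard at two offsets
differing by $1$ or $2$. This forces the guard to have period $2$, a
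contradiction.

Assume $\gamma+\delta\le\eta/(2b)$. For large $n$, the number of good blocks
exceeds $t+g$ by at least $(1-2\eta)n/b$. With $\kappa=(1-2\eta)(1-\eta)^2$, the
number of $y$ with $x\in B(y)$ is therefore at least
\begin{align*}
 &\frac{((1-2\eta)n/b)^{t+g}}{t!\,g!}
  \bigl((1-\eta)(1-1/q)a\bigr)^t\bigl((q-1)a\bigr)^g\\
 &\qquad\ge\kappa^{t+g}q^{-t}\binom nt(q-1)^t\binom ng(q-1)^g.
\end{align*}
The reciprocal of the last quantity, as a constant function on
$\Sigma^{n-t+g}$, is a fractional cover of the regular words.
Lemma~\ref{lem:cover} and \eqref{eq:entropy} give
\[
 |\cC|\le L\,\kappa^{-(t+g)}q^{n(1+\gamma-H_q(\gamma)-H_q(\delta))+o(n)}
 +q^ne^{-\eta^2N/2}.
\]
If $\gamma+\delta$ is small enough in terms of $\eta$, the first term dominates.
The capacity is then at most
$1+\gamma-H_q(\gamma)-H_q(\delta)+(\gamma+\delta)\log_q(1/\kappa)$. Since
$\kappa\to1$ as $\eta\to0$, the proposition follows.
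\end{proof}

\subsection{Large alphabets}

\begin{proposition}\label{prop:large-q}
For fixed $\gamma\ge0$ and $0\le\delta<1$, as $q\to\infty$,
\[
 \Capa_q(\gamma,\delta)\le1-\delta-\frac{h(\delta)+\mu\,h(\gamma/\mu)-o(1)}{\log_2q}.
\]
\end{proposition}

\begin{proof}
Fix a large integer $b$, and cut each word into $N=\lfloor n/b\rfloor$ blocks of
length $b$ and a remainder. Write $t=\sum_it_i$ and $g=\sum_ig_i$, with the $N$
terms of each sum as equal as possible. For large $n$ we have
$|t_i-\delta b|\le2$, $|g_i-\gamma b|\le2$, and $b-t_i\ge2$. Put
\[
 m_i=b-t_i+g_i,\qquad K_i=\binom b{t_i}\binom{m_i}{g_i}.
\]
We construct a fractional cover of $\Sigma^b$ for $t_i$ deletions and $g_i$
insertions.

A block with distinct letters produces at least $K_i(q-b)^{g_i}$ words of length
$m_i$. Indeed, choose the deleted letters, the insertion positions, and inserted
letters that do not occur in the block; the output determines all these choices.
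Such blocks are covered by giving every word in $\Sigma^{m_i}$ the weight
$1/(K_i(q-b)^{g_i})$.

A block with a repeated letter has a subsequence of length $b-t_i$ with a
repeated letter. There are at most $b^2q^{b-t_i-1}$ words of this kind. Pad each
to length $m_i$ with a fixed letter, and add $1$ to the weight of the result.
The total weight is now at most
\[
 q^{b-t_i}\left(\frac{(1-b/q)^{-g_i}}{K_i}+\frac{b^2}{q}\right)
 \le\frac{2q^{b-t_i}}{K_i},
\]
provided that $q$ is large in terms of $b$ and $\gamma$.

Cut each word of $\Sigma^{n-t+g}$ into pieces of lengths $m_1,\dots,m_N$ and a
remainder, and give it the product of the weights of these $N$ pieces. This is a
fractional cover of $\Sigma^n$, of total weight at most
$q^{n-t}\prod_i(2/K_i)$. As $b\to\infty$,
\[
 \frac1b\log_2K_i\longrightarrow h(\delta)+\mu\,h(\gamma/\mu)
\]
uniformly in $i$. Apply Lemma~\ref{lem:cover}, and let $n$, then $q$, then $b$
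tend to infinity.
\end{proof}

\end{document}
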